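\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator\Vol{Vol}
\DeclareMathOperator\Ric{Ric}
\def\d{{\rm d}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\X{\mathcal{X}}
\def\ddb{i\partial\bar\partial}

\begin{document}

\title{Minimal Lagrangians in a Darboux ball: non-uniqueness and failure of volume minimization in negative K\"ahler--Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a minimal Lagrangian in a compact negative K\"ahler--Einstein manifold need be neither unique nor volume minimizing in its Hamiltonian isotopy class. In every complex dimension $n\geq 6$ one class can contain any finite number of disjoint embedded minimal Lagrangians, with volumes arbitrarily close to prescribed values, all inside a Darboux ball. To prove this we (i) find a minimal Lagrangian for the complete K\"ahler--Einstein metric of a domain in a flexible Stein manifold, and (ii) show how to transplant such metrics into compact manifolds while controlling the surrounding symplectic topology.
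\end{abstract}

\section{Introduction}

A closed geodesic on a compact hyperbolic surface is the only geodesic, and the shortest curve, in its free homotopy class. The natural higher-dimensional analogue of such a geodesic is a minimal Lagrangian in a K\"ahler--Einstein (KE) manifold of negative Ricci curvature. This paper asks whether uniqueness and minimality survive. Lee \cite{Lee} obtained positive results in products of Riemann surfaces, and Goldstein \cite{Gold} raised the minimization problem in general.

The most favourable version of the question compares an embedded minimal Lagrangian only with its images under Hamiltonian isotopies. This is the class used by Oh \cite{Oh} in positive curvature and by Thomas--Yau \cite{TY} in Calabi--Yau manifolds.

\paragraph{Convexity.} There is a good deal of evidence for a positive answer.
\begin{itemize}
\item Minimal Lagrangians in negative KE manifolds are strictly stable, cf.~\cite{Oh}. They are also locally unique \cite{LP3} and stable under mean curvature flow \cite{LT}.
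\item Lotay--Pacini \cite{LP1} proved that they are exactly the critical points of the $J$-volume, a functional on totally real submanifolds which agrees with the volume on Lagrangians.
\item The $J$-volume is strictly convex along a natural class of geodesics, and minimal Lagrangians are the zeros of a moment map \cite{LP2}.
\end{itemize}
For K\"ahler metrics of constant scalar curvature, the same formal picture leads to global uniqueness and to global minimization of the energy.

\paragraph{Results on minimal Lagrangians.} We show that for Lagrangians both conclusions are false. Throughout, KE means $\Ric=-g$, and a \emph{Darboux ball} is the image of a closed round ball in $(\R^{2n},\omega_0)$ under a symplectic embedding.

\begin{thm}\label{main.thm}
Let $n\geq 6$ and let $v_1,\dots,v_r,\epsilon$ be positive numbers. There exist a compact KE manifold $M$ of complex dimension $n$, a Darboux ball $B\subset M$ and pairwise disjoint, closed, connected, embedded minimal Lagrangians $L_1,\dots,L_r\subset B$ such that
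\begin{itemize}
\item[(a)] any two of the $L_i$ are related by a Hamiltonian isotopy supported in $B$;
\item[(b)] $|\Vol(L_i)-v_i|<\epsilon$ for each $i$.
\end{itemize}
If $n\geq 7$, the $L_i$ can be taken diffeomorphic to $N\times T^3\times S^4$, where $N$ is any closed connected $(n-7)$-manifold with $TN\otimes\C$ trivial.
\end{thm}

Thus a minimal Lagrangian can be Hamiltonian displaceable, and a Hamiltonian isotopy can divide its volume by an arbitrarily large factor. The manifolds $M$ are complete intersections in products of curves of high genus, so they contain no rational curves.

We first prove a non-compact version.

\begin{thm}\label{complete.thm}
Given the data of Theorem \ref{main.thm}, there is a complex structure on $\R^{2n}$ for which the standard symplectic form $\omega_0$ is the K\"ahler form of a complete KE metric, and which admits minimal Lagrangians $L_1,\dots,L_r$ with the same properties.
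\end{thm}

\paragraph{Results on KE metrics.} A minimal Lagrangian depends only on the metric near it, whereas a Hamiltonian isotopy needs a large region of known symplectic type. We give two results which allow these to be prescribed together.
\begin{itemize}
\item Let $\Omega$ be a Runge domain, with a suitable complete KE metric, in a Stein manifold $W$ of finite type. One can shrink $W$, without changing its symplectic completion, until its KE metric approximates that of $\Omega$. This follows from Propositions \ref{conv.prop} and \ref{thin.prop}.
\item The Cheng--Yau metric of any strictly pseudoconvex Stein domain with trivial tangent bundle is a smooth local limit of compact KE manifolds, cf.~Corollary \ref{limit.cor}.
\end{itemize}

\paragraph{The mechanism.} It remains to find a minimal Lagrangian in a Runge domain of a Stein manifold symplectomorphic to $\R^{2n}$. Ours is a product with two essential factors. The first lies in the hypersurface $xy^2-2y+\sum z_j^2=0$, which is a limit of copies of a \emph{flexible} Stein manifold. This makes the symplectic topology of the product obey an $h$-principle. The second lies in the complement of a cuspidal cubic in $\C^2$, which has the homology of a circle. This removes the middle-dimensional homology of the product, which would prevent it from being Runge in a ball.

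\paragraph{Open problems.} We leave two questions unanswered.

\smallskip
\textit{Low dimensions.} Our method says nothing for $n\leq 5$. Some bound is needed in Theorem \ref{main.thm}, since minimal Lagrangians are non-displaceable when $n\leq 3$, cf.~the end of $\S$\ref{s:proofs}.

\smallskip
\textit{Unobstructed Lagrangians.} The uniqueness argument of \cite{TY} and the programme of Joyce \cite{Joy} assume that Floer homology is unobstructed. Does that assumption restore volume minimization in the negative KE case?

\paragraph{Relation to previous literature.} Goldstein \cite{Gold} proved minimization in the complement of a divisor, and gave an immersed counterexample to global minimization. Lowe--Marques--Neves \cite{LMN} point out that an embedded minimal Lagrangian surface need not minimize in its homology class. We know of no earlier counterexample, either to minimization or to uniqueness, within a Hamiltonian isotopy class in a negative KE manifold.

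On a minimal Lagrangian the area of a disc is a negative multiple of its Maslov index. Closed Lagrangians in $\R^{2n}$ with this property were found by Ekholm--Eliashberg--Murphy--Smith \cite{EEMS}, and their examples guided the choice of our first factor. Its construction is a curved version of those in \cite{LW,Mir}. All the symplectic flexibility we use is due to Cieliebak--Eliashberg \cite{CE,CE2}, Casals--Murphy \cite{CM} and Murphy--Siegel \cite{MS}. Lemma \ref{persist.lem} is a variant of the persistence theorem of \cite{LP3}.

\paragraph{Summary.} The paper is arranged as follows.
\begin{itemize}
\item In $\S$\ref{s:review} we review KE volume forms and minimal Lagrangians, and show that a lower bound on volume forms controls both.
\item In $\S$\ref{s:stein} we collect the symplectic geometry of Stein manifolds that we need.
\item In $\S$\ref{s:transplant} we transplant KE metrics to thin domains and to compact manifolds.
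\item In $\S$\ref{s:model} we construct the model minimal Lagrangian.
\item In $\S$\ref{s:proofs} we prove Theorems \ref{main.thm} and \ref{complete.thm}.
\end{itemize}

\section{Review of minimal Lagrangians in KE manifolds}\label{s:review}

For a real function $\varphi$ on a complex $n$-manifold we set
$$\lambda_\varphi=-\tfrac12\,\d\varphi\circ J,\qquad \omega_\varphi=\d\lambda_\varphi=\ddb\varphi .$$
We abbreviate ``smooth strictly plurisubharmonic'' to \emph{spsh}. For a smooth positive volume form $\nu$ we set $\omega_\nu=\ddb\log\nu$. KE metrics then correspond to volume forms $\mu$ with $\omega_\mu>0$ and $\omega_\mu^n=\mu$.

\begin{dfn}
A volume form $\nu$ is a \emph{barrier} if $\omega_\nu>0$ and $\omega_\nu^n>\nu$.
\end{dfn}

This is an open condition. If $\mu$ is KE and $0<t<1$ then $t\mu$ is a barrier.

\subsection{The Maslov form}

Let $\Theta$ be a nowhere vanishing holomorphic $n$-form. Write a KE volume form as $\mu=e^\varphi\, i^{n^2}\Theta\wedge\overline\Theta$. We call $\varphi$ the \emph{potential} of $\mu$; the K\"ahler form is $\omega=\omega_\varphi$. For a totally real $n$-dimensional submanifold $L$, let $\theta:L\to\R/\pi\Z$ be the argument of $\Theta$ on $TL$.

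\begin{lem}\label{maslov.lem}
$L$ is minimal Lagrangian if and only if $\d\theta+\lambda_\varphi|_L=0$.
\end{lem}

\begin{proof}
The section $e^{\varphi/2}\Theta$ of the canonical bundle has constant length and connection form $\frac12\d\varphi-\partial\varphi=-i\lambda_\varphi$. Along $L$ the section $e^{-i\theta}e^{\varphi/2}\Theta$ is real on $TL$. Hence the Maslov form of \cite{LP1} is
\begin{equation}\label{xi.eq}
\xi=-(\d\theta+\lambda_\varphi|_L).
\end{equation}
We have $\d\xi=-\omega|_L$. On a Lagrangian $\xi=\omega(H,\cdot)$, where $H$ is the mean curvature vector \cite[$\S$4.2]{LP1}. The lemma follows.
\end{proof}

\subsection{Convergence of KE metrics}

\begin{dfn}
A KE manifold $(\Omega,\mu)$ is \emph{tame} if it has a smooth exhaustion function $b\geq 0$ such that $\ddb b$ and $i\partial b\wedge\bar\partial b$ are bounded above by a constant multiple of $\omega_\mu$.
\end{dfn}

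The basic examples come from Cheng--Yau \cite{CY}. Let $U=\{\rho<0\}$, where $\rho$ is an spsh exhaustion of a Stein manifold with trivial canonical bundle and $0$ is a regular value. Then $U$ has a unique complete KE metric, and it is uniformly equivalent to $-\ddb\log(-\rho)$. Its potential differs from $-(n+1)\log(-\rho)$ by a bounded function with bounded derivatives. So $U$ is tame, with $b=-\log(-\rho)+\text{const}$, and the potential is an exhaustion with bounded gradient. Tameness passes to products, finite disjoint unions and free finite quotients.

We use the following form of the Ahlfors--Schwarz lemma.

\begin{lem}\label{schwarz.lem}
Let $(\Omega,\mu)$ be tame. There is a constant $A$ such that, for all $c>0$, any volume form $\nu$ defined near $\{b\leq c\}$ with $\omega_\nu>0$ and $\omega_\nu^n\geq\nu$ satisfies
$$\nu\leq\Big(\frac{c+A}{c-b}\Big)^{2n}\mu\quad\text{on }\{b<c\}.$$
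In particular $\nu\leq\mu$ for every barrier $\nu$ on $\Omega$.
\end{lem}

\begin{proof}
The function $f=(1-b/c)^{2n}\nu/\mu$ attains its maximum over $\{b\leq c\}$ at a point where $b<c$. At that point
$$\omega_\nu\leq\omega_\mu+2n\Big(\frac{\ddb b}{c-b}+\frac{i\partial b\wedge\bar\partial b}{(c-b)^2}\Big)\leq\Big(1+\frac{A}{c-b}\Big)^2\omega_\mu ,$$
with $A$ independent of $c$ and $\nu$. Taking $n$th powers gives $\max f\leq(1+A/c)^{2n}$, which is the stated bound. For the last claim let $c\to\infty$.
\end{proof}

\begin{prop}\label{conv.prop}
Let $(\Omega,\mu)$ be tame and let $K_j$ be increasing compact sets whose interiors cover $\Omega$. Let $\mu_j$ be KE volume forms defined near $K_j$, with $\mu_j\geq(1-\delta_j)\mu$ on $K_j$ and $\delta_j\to0$. Then $\mu_j\to\mu$ smoothly on compact sets.
\end{prop}

\begin{proof}
By Lemma \ref{schwarz.lem}, $u_j=\log(\mu_j/\mu)$ tends to zero locally uniformly. In coordinates $u_j$ solves
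$${\det}_+(g_{a\bar b}+u_{a\bar b})-e^u\det(g_{a\bar b})=0,$$
where $\det_+$ is the determinant on positive Hermitian matrices and zero on the others. This equation is degenerate elliptic, has $u=0$ as a solution, and is smooth and uniformly elliptic near that solution. For such equations, Savin's theorem \cite[Theorem 1.1]{Sav} says that a solution which is sufficiently small in $C^0$ on a ball is small in $C^{2,\alpha}$ on a smaller ball. Schauder estimates then give smooth convergence.
\end{proof}

\subsection{Persistence}

\begin{lem}\label{persist.lem}
Let $\varphi_j$ and $\varphi$ be potentials, with respect to the same $\Theta$, of KE metrics on an open set $O$, with $\varphi_j\to\varphi$ smoothly on compact sets. Let $L\subset O$ be a closed embedded minimal Lagrangian for $\omega_\varphi$. Let $\chi\in C^\infty_c(O)$ equal $1$ near $L$, and set $\tilde\varphi_j=\varphi_j+\chi(\varphi-\varphi_j)$.

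For large $j$ there are diffeomorphisms $F_j$, supported in ${\rm supp}\,\chi$ and tending smoothly to the identity, such that $F_j^*\omega_{\varphi_j}=\omega_{\tilde\varphi_j}$ and $F_j(L)$ is minimal Lagrangian for $\omega_{\varphi_j}$.
\end{lem}

\begin{proof}
Moser's argument gives diffeomorphisms $f_j\to{\rm id}$, supported in ${\rm supp}\,\chi$, with $f_j^*\lambda_{\varphi_j}-\lambda_{\tilde\varphi_j}$ exact. Choose a Weinstein neighbourhood of $L$ for $\omega_\varphi$ inside $\{\chi=1\}$, and let $L_u$ be the graph of $\d u$. Let $\xi_j(u)$ be the Maslov form of $f_j(L_u)$ for $\omega_{\varphi_j}$, pulled back to $L$.

The two terms of \eqref{xi.eq} have the same cohomology classes as they do for $L$ and $\varphi$: the first by homotopy invariance, the second by construction. So $\xi_j(u)$ is exact, and it vanishes if and only if $\d^*\xi_j(u)=0$. Here $\d^*$ refers to the fixed metric on $L$.

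Consider $u\mapsto\d^*\xi_j(u)$ as a map $C^{4,\alpha}\to C^{0,\alpha}$ between functions with mean zero on each component. Near $0$ these maps converge in $C^1$ to the corresponding map for $\varphi$. The limit vanishes at $0$, and its derivative there is $\pm\Delta(\Delta+1)$ with $\Delta=\d^*\d$, cf.~\cite{LP3,Oh}. This operator is invertible, so there are solutions $u_j\to0$. By elliptic regularity they are smooth and converge smoothly.

Let $F_j$ be the composition of $f_j$ with a small Hamiltonian diffeomorphism, supported in the Weinstein neighbourhood, which takes $L$ to $L_{u_j}$.
\end{proof}

\section{Symplectic geometry of Stein manifolds}\label{s:stein}

A \emph{Stein domain} is a regular sublevel set $\{\rho\leq c\}$ of an spsh exhaustion. A Stein manifold has \emph{finite type} if it has an spsh exhaustion with compact critical set.

The Liouville field $Z_\varphi$ of an spsh function is defined by $\omega_\varphi(Z_\varphi,\cdot)=\lambda_\varphi$; it is half the gradient of $\varphi$. We call an spsh exhaustion \emph{complete} if $Z_\varphi$ is complete. The potential of a Cheng--Yau metric is complete, since it has bounded gradient for a complete metric. By Eliashberg--Gromov \cite{EG}, all complete spsh exhaustions of a given Stein manifold define symplectomorphic forms.

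\subsection{Changing the potential}

We need a version of this last fact which keeps track of a Lagrangian.

\begin{lem}\label{glue.lem}
Let $\rho$ be an spsh exhaustion of $W$, let $a<b$, and let $\varphi$ be spsh near $\{\rho\leq b\}$. There is a complete spsh exhaustion $\psi$ of $W$ with
$$\psi=\varphi\ \text{ near }\{\rho\leq a\},\qquad \psi\geq\varphi\ \text{ on }\{\rho\leq b\},\qquad\psi=h\circ\rho\ \text{ near }\{\rho\geq b\},$$
where $h$ is convex, $h'=1$ on $(-\infty,a]$ and $h'\to\infty$.
\end{lem}

\begin{proof}
Choose such an $h$ with $h\circ\rho<\varphi-1$ on $\{\rho\leq a\}$ and $h\circ\rho>\varphi+1$ on $\{\rho=b\}$. On $\{\rho\leq b\}$ let $\psi$ be a regularized maximum of $\varphi$ and $h\circ\rho$, and set $\psi=h\circ\rho$ elsewhere. Writing $g=\log h'(\rho)$, we have
\begin{equation}\label{liouville.eq}
\lambda_{h\circ\rho}=e^g\lambda_\rho,\qquad Z_{h\circ\rho}=\frac{Z_\rho}{1+\d g(Z_\rho)} .
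\end{equation}
So the proper function $g$ grows at rate at most $1$ along $Z_{h\circ\rho}$, which gives completeness.
\end{proof}

\begin{lem}\label{moser.lem}
Let $\varphi_0$ be an spsh function and $\varphi_1$ a complete spsh exhaustion on $W$. Let $L$ be a closed $n$-dimensional submanifold on which $\lambda_{\varphi_0}$ and $\lambda_{\varphi_1}$ are closed and cohomologous. Then any compact set containing $L$ has a neighbourhood in $(W,\omega_{\varphi_0})$ which embeds symplectically in $(W,\omega_{\varphi_1})$, by a map preserving each component of $L$.
\end{lem}

\begin{proof}
Apply Lemma \ref{glue.lem} with $\rho=\varphi_1$ and $\varphi=\varphi_0$, where $\{\varphi_1<a\}$ contains the given compact set. The form $\lambda_{h\circ\varphi_1}-\lambda_\psi$ has compact support and is exact on $L$. Subtracting the differential of a compactly supported function, we make it vanish on $TL$. Moser's vector field for the linear path from $\omega_\psi$ to $\omega_{h\circ\varphi_1}$ is then tangent to $L$. Its flow gives a symplectomorphism $(W,\omega_\psi)\to(W,\omega_{h\circ\varphi_1})$ preserving each component of $L$.

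Now let $G$ move each point $p$ along $Z_{\varphi_1}$ for time $g(p)=\log h'(\varphi_1(p))$. Since $\lambda_{\varphi_1}(Z_{\varphi_1})=0$, we have $G^*\lambda_{\varphi_1}=e^g\lambda_{\varphi_1}=\lambda_{h\circ\varphi_1}$. The map $G$ is injective because $g$ is non-decreasing along flow lines, and it is the identity near $L$. Compose the two maps.
\end{proof}

\begin{dfn}
Let $\Lambda\subset\R^{2n}$ be a closed Lagrangian. A \emph{copy of $\Lambda$} in a symplectic $2n$-manifold is its image under a symplectic embedding of a closed round ball containing $\Lambda$ in its interior.
\end{dfn}

A symplectic embedding of a closed ball in $\R^{2n}$ extends to a compactly supported Hamiltonian diffeomorphism. Hence any two copies of $\Lambda$ in $\R^{2n}$ are related by a compactly supported Hamiltonian isotopy.

\subsection{Flexible Stein domains}

A Weinstein domain of real dimension $2n\geq6$ is \emph{flexible} if, after a Weinstein homotopy, its handles of index $n$ are attached along loose Legendrians. We use the same word for Stein domains and for Stein manifolds of finite type. Only the following results are needed.
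\begin{itemize}
\item[(F1)] For $k\geq2$ the affine manifold $X=\{xy^2+z_1^2+\dots+z_k^2=1\}\subset\C^{k+2}$ is flexible \cite[Theorem 1.1]{CM}.
\item[(F2)] The product of a flexible Weinstein manifold with any Weinstein manifold of finite type is flexible \cite[Proposition 3.4]{MS}.
\item[(F3)] Attach to a Stein domain of complex dimension $n\geq 3$ a smooth cobordism with handles of index at most $n$, over which $J$ extends as an almost complex structure. Then the Stein structure extends over the cobordism, which can be made flexible \cite[Chapter 13]{CE}. If the original domain is flexible, so is the union.
\item[(F4)] Two flexible Weinstein structures which are homotopic as non-degenerate $2$-forms are Weinstein homotopic, and so have symplectomorphic completions \cite[Theorem 14.5]{CE}.
\item[(F5)] Let $Z_0\subset\C^n$, $n\geq3$, be a compact smooth domain with $H_n(Z_0;G)=0$ for every abelian group $G$. Any defining Morse function for $Z_0$ with indices at most $n$ extends to a Morse function on $\C^n$ with indices at most $n$, equal to $|z|^2$ outside a compact set \cite[Lemma 2.1]{CE2}.
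\end{itemize}

By a \emph{flexible ball} we mean a flexible Stein domain diffeomorphic to a closed ball. Its interior $W$ has finite type, is exhausted by flexible balls, and carries a nowhere vanishing holomorphic $n$-form. By (F4) and \cite{EG},
\begin{equation}\label{standard.eq}
(W,\omega_\psi)\cong(\R^{2n},\omega_0)\quad\text{for every complete spsh exhaustion }\psi .
\end{equation}

\begin{prop}\label{ball.prop}
Let $Z_0$ be a flexible Stein domain of dimension $n\geq3$ with $H_n(Z_0;G)=0$ for all $G$. Suppose that it has a smooth embedding in $\C^n$ under which its complex structure is homotopic to the standard one, as an almost complex structure. Then $Z_0$, with its given complex structure, is a sublevel set of a flexible ball. The same conclusion holds for a finite disjoint union of flexible balls.
\end{prop}

\begin{proof}
By (F5), a large round ball is obtained from $Z_0$ by attaching handles of index at most $n$. For a union of balls, $1$-handles suffice. In both cases $J$ extends over the handles as an almost complex structure, so (F3) applies.
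\end{proof}

\section{Transplanting KE metrics}\label{s:transplant}

By Proposition \ref{conv.prop}, to approximate a tame KE metric it is enough to bound volume forms from below. We do this twice, each time by extending a barrier.

\subsection{Thin domains}

We use the surrounding theorem of Cieliebak--Eliashberg \cite[Theorem 8.5]{CE}, in the following form.
\begin{itemize}
\item[(S)] Let $\rho$ be an spsh Morse exhaustion with regular value $0$. Let $p$ be the only critical point on the lowest positive critical level, and let $\Delta\subset\{\rho\geq0\}$ be its stable disc for $Z_\rho$. For any neighbourhood $O$ of $\{\rho\leq0\}\cup\Delta$ there is an spsh Morse exhaustion $\rho'$, with the same critical points and regular value $0$, such that $\{\rho\leq0\}\cup\Delta\subset\{\rho'<0\}$ and $\{\rho'\leq0\}\subset O$.
\end{itemize}

\begin{prop}\label{thin.prop}
Let $W$ be a Stein manifold of finite type, $K\subset W$ a holomorphically convex compact set and $\nu$ a barrier defined near $K$. There is an spsh exhaustion $\rho$ of $W$ such that $U=\{\rho<0\}$ contains $K$ and all critical points of $\rho$, and carries a barrier equal to $\nu$ near $K$.
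\end{prop}

\begin{proof}
By \cite[Theorem 5.1.6]{Hor} there is an spsh exhaustion $\rho$, negative on $K$, such that $\nu$ is defined near $\{\rho\leq0\}$. Using Lemma \ref{glue.lem} and a perturbation, we may assume that $\rho$ is Morse, with finitely many critical points lying on distinct non-zero levels. We argue by induction on the number of critical points in $\{\rho>0\}$.

Let $p$ and $\Delta$ be as in (S). The disc $\Delta$ is isotropic, hence totally real. So the squared distance $f$ to $\Delta$, in any Hermitian metric, satisfies $f=0$, $\d f=0$ and $\ddb f>0$ along $\Delta\cap\{\rho>0\}$.

Choose $t>0$ so that $\nu$ is a barrier near $\{\rho\leq3t\}$, and a volume form $\nu'$ on $W$ equal to $\nu$ near that set. Choose $\chi\geq0$ which vanishes on $\{\rho\leq t\}$ and equals $1$ on $\{\rho\geq2t\}$. Near $\{\rho\leq0\}\cup\Delta$ set $\nu''=e^{A\chi f}\nu'$. At points of $\Delta$,
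$$\nu''=\nu',\qquad\omega_{\nu''}=\omega_{\nu'}+A\chi\,\ddb f .$$
The barrier inequalities therefore hold on $\Delta\cap\{\rho\leq 3t\}$ for every $A\geq0$, and on the rest of $\Delta$ for large $A$. By openness, $\nu''$ is a barrier on a neighbourhood $O$ of $\{\rho\leq0\}\cup\Delta$.

Replacing $(\rho,\nu)$ by $(\rho',\nu'')$, with $\rho'$ given by (S), reduces the number of critical points in $\{\rho>0\}$.
\end{proof}

\subsection{Compact manifolds}

\begin{prop}\label{compact.prop}
Let $U$ be a connected Stein $n$-manifold with trivial tangent bundle and let $\nu$ be a barrier on $U$. Let $K\subset U$ be compact and $\delta>0$. There exist a compact connected KE manifold $(M,\mu_M)$ and an open holomorphic embedding $e$ of a neighbourhood of $K$ in $M$, such that $e^*\mu_M\geq(1-\delta)\nu$ on $K$. We can take $M$ to be a complete intersection in a power of a Fermat curve.
\end{prop}

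\begin{proof}
\emph{Step 1: algebraic approximation.} By the Oka--Grauert principle $TU$ is holomorphically trivial. Adding $n$ zero coordinates to a proper holomorphic embedding, we therefore obtain $U\subset\C^m$ with trivial normal bundle. By Cartan's Theorem B there are entire functions $f_1,\dots,f_{m-n}$ vanishing on $U$, with independent differentials along $U$. Let $\pi$ be a holomorphic retraction of a tubular neighbourhood onto $U$. Write $\|z\|=\max|z_j|$, and rescale so that $\|z\|<\frac12$ on $K$.

Approximate the $f_i$ on $\{\|z\|\leq 10\}$ by generic polynomials. These define a smooth connected complete intersection $\X\subset(\P^1)^m$ of ample divisors. Multiply the coordinates of $\X$ by generic complex numbers close to $1$. By Sard's theorem, and because each $z_j:\X\to\P^1$ has finitely many critical values, we may then assume:
\begin{itemize}
\item[(i)] no $z_j:\X\to\P^1$ has a critical value on the unit circle;
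\item[(ii)] for each $I\subset\{1,\dots,m\}$, every tuple of roots of unity is a regular value of $(z_j)_{j\in I}$ on $\X$.
\end{itemize}
If the approximation is close enough, $\X$ meets a thin tube about $U\cap\{\|z\|\leq6\}$ in a graph over $U$. This graph cuts out an open and closed subset of $\X\cap\{\|z\|<5\}$, on which $\pi^*\nu$ is a barrier. We identify a neighbourhood of $K$ with its lift to the graph; then $\|z\|<\frac34$ on $K$.

On any bounded part of $\X^\circ=\X\cap\C^m$, a volume form becomes a barrier when multiplied first by $e^{A|z|^2}$, with $A$ large, and then by a small constant. Using this away from the graph, we obtain a barrier $\nu_0$ near $\X\cap\{\|z\|\leq4\}$ which equals $\nu$ on $K$.

\smallskip
\emph{Step 2: extension to $\X^\circ$.} Let $\eta=\sum_j\ddb\log(1+|z_j|^2)$, a K\"ahler form on $\X$, and let
$$\sigma=\frac1s\log\sum_j(1+|z_j|^2)^s+\frac1s\sum_j\log(1+|z_j|^2)-\log7 .$$
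Then $\ddb\sigma\geq\eta/s$. Fix $s$ so large that $\sigma<0$ on $\{\|z\|\leq2\}$; note that $\sigma>0$ on $\{\|z\|\geq3\}$. For large $A$, glue $\nu_0$ to $e^{A\sigma}\eta^n$ by taking a regularized maximum of their logarithms. This gives a volume form $\nu_1$ on $\X^\circ$ which equals $\nu_0$ near $\{\|z\|\leq2\}$ and equals $e^{A\sigma}\eta^n$ on $\{\|z\|\geq 3\}$. It satisfies $\omega_{\nu_1}\geq c\eta$ for some $c>0$, and $\nu_1/\eta^n$ grows at most polynomially.

For $\ell\geq1$ put
$$\Gamma(t)=\frac{1+t^2}{2t^{2\ell}},\qquad\nu_2=\Gamma\big(\max(1,\|z\|)\big)\,\nu_1 .$$
The function $\Gamma$ is decreasing, $\Gamma(1)=1$, and $\Gamma(at)\leq a^{-2\ell}\Gamma(t)$ for $0<a\leq1$. On $\{\|z\|\leq2\}$ we have $\nu_2\leq\nu_1<\omega_{\nu_1}^n$, and elsewhere $\nu_2\leq\|z\|^{2-2\ell}\nu_1$. So we can fix a large $\ell$ and some $\kappa>0$ such that
\begin{equation}\label{slack.eq}
(1+\kappa)\nu_2\leq\omega_{\nu_1}^n\ \text{ on }\X^\circ,\qquad\nu_2/\eta^n\to0\ \text{ as }\|z\|\to\infty .
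\end{equation}

\smallskip
\emph{Step 3: a barrier on a branched cover.} Let $C_d$ be the projective Fermat curve $z^d+w^d=1$, with $d\geq4$. The map $z:C_d\to\P^1$ is branched only over the $d$th roots of unity. Let $M\subset C_d^m$ be the preimage of $\X$. It is smooth by (ii). Being a complete intersection of ample divisors, it is connected, and its canonical bundle is ample by adjunction. So it has a KE volume form $\mu_M$ \cite{Aub,Yau}.

Let $M^\circ\subset M$ be the set where all $w_j$ are finite and non-zero. There the projection to $\X^\circ$ is a local biholomorphism, and we omit pull-backs from the notation. On $M^\circ$ define
$$\beta=\nu_1\prod_j\Gamma(|w_j|),\qquad\text{so that}\qquad\omega_\beta=\omega_{\nu_1}+\sum_j\frac{i\,\d w_j\wedge\d\bar w_j}{(1+|w_j|^2)^2}.$$
We claim that $\beta$ is a barrier when $d$ is large. Set $a_j=|w_j|/\max(1,|z_j|)$ and $a=\min(1,a_1,\dots,a_m)$. The properties of $\Gamma$ give
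\begin{equation}\label{beta.eq}
\beta\leq a^{-2\ell m}\nu_2\leq C a^{-2\ell m}\eta^n,
\end{equation}
with $C$ independent of $d$. Fix $a_0<1$ with $a_0^{-2\ell m}<1+\kappa$. Where $a\geq a_0$, \eqref{slack.eq} and \eqref{beta.eq} give $\beta<\omega_{\nu_1}^n\leq\omega_\beta^n$.

Suppose instead that $a=a_j<a_0$, and take $d$ with $a_0^d\leq\frac12$. Then $|1-z_j^d|\leq\frac12\max(1,|z_j|^d)$, so $\frac12\leq|z_j|^d\leq2$ and $|w_j|\leq2$. For large $d$, (i) bounds $|\d z_j|_\eta$ from below independently of $d$. Moreover
$$\d w_j=-(z_j/w_j)^{d-1}\d z_j,\qquad|z_j/w_j|^{d-1}\geq\tfrac12a^{-(d-1)} .$$
Since $\omega_{\nu_1}\geq c\eta$, it follows that $\omega_\beta^n\geq c'a^{-2(d-1)}\eta^n$, with $c'>0$ independent of $d$. For large $d$ this exceeds the right-hand side of \eqref{beta.eq} for all $a<a_0$. This proves the claim.

\smallskip
\emph{Step 4: comparison.} By (ii), the Jacobian of $M\to\X$ vanishes to order $d-1$ along each of the normal crossing divisors $\{w_j=0\}$. Also $|z_j|\leq1+|w_j|$, so $a\geq\frac12\prod_j\min(1,|w_j|)$. Hence
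$$\frac{\beta}{\mu_M}\leq C(d)\,\frac{\nu_2}{\eta^n}\prod_j\min(1,|w_j|)^{2(d-1)-2\ell m}.$$
If $d-1>\ell m$ this tends to zero at $M\setminus M^\circ$, so $\beta/\mu_M$ attains its maximum in $M^\circ$. At that point $\omega_\beta\leq\omega_{\mu_M}$, whence $\beta<\omega_\beta^n\leq\mu_M$. Thus $\beta\leq\mu_M$ on all of $M^\circ$.

Let $e$ be the section over $\{\|z\|<1\}$ given by the principal branches $w_j=(1-z_j^d)^{1/d}$. As $d\to\infty$ these tend to $1$ uniformly on $K$, so $e^*\beta\to\nu$ uniformly on $K$.
\end{proof}

\begin{cor}\label{limit.cor}
Let $(U,\mu)$ be a connected tame KE manifold which is Stein and has trivial tangent bundle. There are compact KE manifolds $M_j$, and open holomorphic embeddings $e_j$ into $M_j$ of open sets exhausting $U$, such that $e_j^*\mu_{M_j}\to\mu$ smoothly on compact sets.
\end{cor}

\begin{proof}
Apply Proposition \ref{compact.prop} to the barriers $(1-1/j)\mu$, with $\delta=1/j$ and exhausting compact sets. Then apply Proposition \ref{conv.prop}.
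\end{proof}

\section{A minimal Lagrangian in a flexible manifold}\label{s:model}

We call an open subset of a Stein manifold $W$ \emph{Runge} if it is exhausted by compact sets which are holomorphically convex in $W$. This property is transitive and is preserved by products. It holds for open sublevel sets of continuous plurisubharmonic exhaustions.

\subsection{The flexible factor}

Fix $k\geq3$. For $(x,y,z)\in\C\times\C\times\C^k$ set
$$P=xy^2-2y+q(z),\qquad q(z)=z_1^2+\dots+z_k^2,\qquad Y_t=\{P=t\}.$$
The vector field
$$\zeta=x^2\partial_x-\tfrac12(1+xy)\partial_y$$
satisfies $\d P(\zeta)=1$, so each $Y_t$ is smooth. The group $\C^*$ acts on $Y_0$ by
$$\tau\cdot(x,y,z)=(\tau^2x,\tau^{-2}y,\tau^{-1}z).$$
The polynomial $P$ has weight $-2$. Hence the Poincar\'e residue $\Theta$ of $\d x\wedge\d y\wedge\d z_1\wedge\dots\wedge\d z_k/P$ has weight $2-k$. This weight is negative, which is the reason for taking $k\geq3$.

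The real points of $Y_0\cap\{x=1\}$ form the $k$-sphere $S=\{(y-1)^2+|z|^2=1\}$. Let $B_R\subset\C^{k+2}$ be the open ball of radius $R$ about the origin. Take $R$ so large that $D=Y_0\cap B_R$ is connected, has smooth boundary and contains $S$.

\begin{prop}\label{first.prop}
The Cheng--Yau metric of $D$ admits an embedded minimal Lagrangian $L_D$, diffeomorphic to the mapping torus of $(y,z)\mapsto(y,-z)$ on $S$. For even $k$ this is $S^1\times S^k$.
\end{prop}

\begin{proof}
Let $\varphi$ be the potential with respect to $\Theta$. By uniqueness of the metric, $\varphi$ is invariant under $S^1\subset\C^*$ and under complex conjugation.

For $p\in S$ the function $s\mapsto|e^s\cdot p|^2$ is convex, so $I_p=\{s\in\R:e^s\cdot p\in D\}$ is an interval containing $0$. It is bounded unless $p=(1,0,0)$, in which case it is bounded only above. On $I_p$ consider
$$G_p(s)=\varphi(e^s\cdot p)-2(k-2)s .$$
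This function is strictly convex, because $\varphi$ is spsh and $S^1$-invariant and the orbit is immersed. It tends to $+\infty$ at finite endpoints, because $\varphi$ is an exhaustion. For $p=(1,0,0)$ it also tends to $+\infty$ as $s\to-\infty$, because $e^s\cdot p\to0\in D$ and $k>2$. So $G_p$ has a unique critical point $s(p)$, which is smooth in $p$ by the implicit function theorem. Set
$$L_D=\{e^{s(p)+it}\cdot p\ :\ p\in S,\ t\in\R\}.$$

The action identifies $Y_0\cap\{x\neq0\}$ with $(\C^*\times Q)/{\pm1}$, where $Q=Y_0\cap\{x=1\}$. The element $-1$ acts on $Q$ by $z\mapsto-z$, preserving $S$ and the function $s(p)$. So $L_D$ is embedded, totally real and of the stated diffeomorphism type.

In these coordinates $\Theta$ is a constant multiple of $\tau^{2-k}\,\d\log\tau\wedge\Theta_Q$, with $\Theta_Q$ real on $S$. Hence $\d\theta=(2-k)\,\d t$ on $L_D$.

Conjugation reverses the sign of $\lambda_\varphi$, so $\lambda_\varphi$ vanishes on the slice $t=0$ of $L_D$. By $S^1$-invariance it vanishes on every slice. Finally $\lambda_\varphi(\partial_t)=\frac12\partial_s\varphi=k-2$, by the choice of $s(p)$. Thus $\d\theta+\lambda_\varphi=0$ on $L_D$, and Lemma \ref{maslov.lem} applies.
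\end{proof}

\begin{prop}\label{runge.prop}
$D$ is biholomorphic to a relatively compact Runge domain in the flexible manifold $X$ of {\rm(F1)}.
\end{prop}

\begin{proof}
Let $\Phi_t$ be the local flow of $\zeta$. For small $t>0$ the maps $\Phi_{\pm t}$ are defined and close to the identity on $B_{3R}$, and $\Phi_t$ embeds $\overline D$ in $Y_t$. For $R'<R$,
$$\Phi_t(Y_0\cap\overline B_{R'})=\{p\in Y_t\cap B_{2R}:|\Phi_{-t}(p)|\leq R'\}.$$
This compact set is holomorphically convex in $Y_t\cap B_{2R}$, which is Runge in $Y_t$. So $\Phi_t(D)$ is Runge in $Y_t$.

To identify $Y_t$ with $X$ we use an exponential substitution, as in \cite{FMJ}. There is an entire function $g$ with $t+2y=te^{2y/t}-y^2g(y)$. The equation of $Y_t$ becomes
$$(x+g(y))\,y^2+q(z)=te^{2y/t}.$$
Hence the automorphism
$$(x,y,z)\mapsto\big(t^{-1}e^{-2y/t}(x+g(y)),\ y,\ t^{-1/2}e^{-y/t}z\big)$$
of $\C^{k+2}$ maps $Y_t$ onto $X$.
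\end{proof}

\subsection{The factor with no middle homology}

Let $V=\{(a,b)\in\C^2:a^2+b^3\neq0\}$. This affine surface is diffeomorphic to $V'\times\R$, where $V'$ is the complement of a trefoil knot in $S^3$. So it has the integral homology of a circle.

Let $E=\{a^2+b^3=1\}$, a once-punctured torus. The map $(a,b,w)\mapsto(w^3a,w^2b)$ identifies $V$ with a free quotient $(E\times\C^*)/\Z_6$. Let $\Sigma$ be the intersection of $E$ with a large ball about the origin. For $h>0$ set
$$A_h=\{e^{-h}<|w|<e^h\},\qquad V_h=(\Sigma\times A_h)/\Z_6 .$$
The domain $V_h$ is relatively compact in $V$. It is Runge, being cut out by the invariant plurisubharmonic functions $|a|^2+|b|^2$ and $\big|\log|w|\big|$ on $E\times\C^*$. The product of the complete hyperbolic metrics makes it a tame KE manifold.

Let $\gamma\subset\Sigma$ be the simple closed geodesic homotopic to the boundary. It is unique, so $\Z_6$ acts on it by rotations. The unit circle is a geodesic of $A_h$, of length $\pi^2/h$. We conclude the following.

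\begin{lem}\label{second.lem}
The embedded torus $L_V=(\gamma\times S^1)/\Z_6$ is a minimal Lagrangian in $V_h$ for every $h>0$. Its area is a constant multiple of $1/h$.
\end{lem}

\subsection{The product}

Let $N$ be a closed connected manifold, possibly a point, with $TN\otimes\C$ trivial. Let $T$ be a Grauert tube of $N$. This is a Stein manifold of finite type which deformation retracts onto $N$, and $N$ is the fixed set of an antiholomorphic involution. Let $T'\Subset T$ be a smaller invariant tube. The involution is an isometry of the Cheng--Yau metric of $T'$, so $N$ is a totally geodesic Lagrangian. Set $n=\dim N+k+3$ and
$$Z=V\times T\times X,\qquad\Omega_h=V_h\times T'\times D,\qquad L=L_V\times N\times L_D .$$
By Proposition \ref{runge.prop}, $\Omega_h$ is a relatively compact Runge domain in $Z$. Its product metric is KE and tame. The submanifold $L$, which does not depend on $h$, is minimal Lagrangian in $\Omega_h$. Its volume takes every positive value as $h$ varies.

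\begin{prop}\label{product.prop}
For each $h>0$, $\Omega_h$ is a relatively compact Runge domain in the interior of a flexible ball.
\end{prop}

\begin{proof}
Let $Z_0\supset\overline\Omega_h$ be a large sublevel set of the sum of finite type exhaustions of the three factors. We check the hypotheses of Proposition \ref{ball.prop}. Flexibility follows from (F1) and (F2).

The manifold $T\times X$ is Stein of complex dimension $n-2$. Any compact subset can therefore be isotoped into an arbitrarily small neighbourhood of a finite spine $\Pi$ of real dimension at most $n-2$. In particular $Z_0$ has the homology of $S^1\times\Pi$, a complex of dimension at most $n-1$. So $H_n(Z_0;G)=0$ for all $G$.

The complex tangent bundle of $T$ is trivial by assumption. That of the hypersurface $X$ is stably trivial, hence trivial, since its rank is at least the homotopy dimension of $X$. The Smale--Hirsch theorem gives a smooth immersion $\iota:T\times X\to\C^{n-2}$ whose differential is homotopic to a complex trivialization.

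Consider the immersion ${\rm id}\times\iota:\R\times T\times X\to\R\times\C^{n-2}$. Its target has dimension greater than $2\dim\Pi$. After a $C^1$-small perturbation it is therefore injective on $\{0\}\times\Pi$, and so is an embedding near that set. Hence on any compact domain it is regularly homotopic to an embedding.

Taking the product with the identity of $V'$ gives an embedding $Z_0\to V\times\C^{n-2}\subset\C^n$, regularly homotopic to ${\rm id}_V\times\iota$. It pulls back the standard complex structure to one homotopic to that of $Z_0$.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

For $n=6$ take $k=3$ and let $N$ be a point. For $n\geq7$ take $k=4$ and $\dim N=n-7$, so that $L\cong N\times T^3\times S^4$.

\subsection{The complete case}

\begin{proof}[Proof of Theorem \ref{complete.thm}]
\emph{Step 1: the Hamiltonian isotopy class.} Choose $h_i$ so that $L$ has volume $v_i$ in $\Omega_{h_i}$, and let $h_0=\max h_i$. Proposition \ref{product.prop} places $\Omega_{h_0}$ in the interior $W_0$ of a flexible ball. Each $\Omega_{h_i}$ is then Runge in $W_0$. Fix a holomorphic volume form $\Theta_0$ on $W_0$, with argument $\theta_0$ along $L$.

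By \cite[Theorem 5.1.6]{Hor} and Lemma \ref{glue.lem}, there is a complete spsh exhaustion $\psi_0$ of $W_0$ which agrees near $L$ with the potential of $\Omega_{h_0}$. Thus $\lambda_{\psi_0}|_L=-\d\theta_0$. Use \eqref{standard.eq} to identify $(W_0,\omega_{\psi_0})$ with $\R^{2n}$. Let $\Lambda$ be the image of $L$, and let $B_0\subset W_0$ correspond to a closed round ball containing $\Lambda$ in its interior. Choose a flexible ball $Q\subset W_0$, a sublevel set, whose interior contains $B_0$ and $\overline\Omega_{h_0}$.

By Proposition \ref{ball.prop}, a disjoint union $Q^1\sqcup\dots\sqcup Q^r$ of replicas of $Q$ is a sublevel set in the interior $W$ of a flexible ball. Let $L^i$, $B^i$ and $\Omega^i$ be the replicas in $Q^i$ of $L$, $B_0$ and $\Omega_{h_i}$. Then $\Omega=\bigsqcup\Omega^i$ is Runge in $W$ and has a tame KE volume form $\mu$. For this metric $L^i$ is minimal Lagrangian of volume $v_i$.

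Fix a holomorphic volume form $\Theta$ on $W$, and let $\varphi$ be the potential of $\mu$. By Lemma \ref{glue.lem} there is an spsh function $\varphi_0$ on $W$ equal to $\psi_0$ near each $B^i$. Thus each $L^i$ is a copy of $\Lambda$ in $(W,\omega_{\varphi_0})$. Since $Q^i$ is simply connected, $\Theta/\Theta_0$ has a logarithm there. Lemma \ref{maslov.lem} now gives
\begin{equation}\label{periods.eq}
[\lambda_{\varphi_0}]=-[\d\theta_0]=-[\d\theta]=[\lambda_\varphi]\quad\text{in }H^1(L^i;\R).
\end{equation}

\smallskip
\emph{Step 2: the metric.} Exhaust $\Omega$ by compact sets $K_j$ which are holomorphically convex in $W$. Apply Proposition \ref{thin.prop} to $K_j$ and the barrier $(1-1/j)\mu$, obtaining domains $U_j=\{\rho_j<0\}$. Let $\mu_j$ be the Cheng--Yau volume form of $U_j$, with potential $\varphi_j$. Lemma \ref{schwarz.lem}, applied on $U_j$, gives $\mu_j\geq(1-1/j)\mu$ on $K_j$. By Proposition \ref{conv.prop}, $\varphi_j\to\varphi$ smoothly on compact subsets of $\Omega$.

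Apply Lemma \ref{persist.lem} to $\bigsqcup L^i$, fix a large $j$, and write $U=U_j$ and $\rho=\rho_j$. We obtain an spsh function $\tilde\varphi$ on $U$ and a symplectomorphism
$$F:(U,\omega_{\tilde\varphi})\to(U,\omega_{\varphi_j})$$
such that the $L_i=F(L^i)$ are disjoint embedded minimal Lagrangians with $|\Vol(L_i)-v_i|<\epsilon$. The function $\tilde\varphi$ equals $\varphi$ near each $L^i$. It equals $\varphi_j$ outside a compact set, so it is a complete exhaustion.

\smallskip
\emph{Step 3: the symplectic type.} Choose $a<b<0$ such that $\{\rho<a\}$ contains the $L^i$ and all critical points of $\rho$. Lemma \ref{glue.lem} gives a complete spsh exhaustion $\psi$ of $W$, equal to $\tilde\varphi$ near $\{\rho\leq a\}$ and to $h\circ\rho$ near $\{\rho\geq b\}$.

Let $h_*:[b,0)\to\R$ be convex and equal to $h$ near $b$, with $h_*$ and $h_*'$ tending to infinity at $0$. Define $\psi'$ on $U$ to be $\psi$ on $\{\rho\leq b\}$ and $h_*\circ\rho$ elsewhere. By \eqref{liouville.eq} it is a complete spsh exhaustion of $U$.

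Neither $\psi$ nor $\psi'$ has a critical point in $\{\rho\geq b\}$. So $(W,\lambda_\psi)$ and $(U,\lambda_{\psi'})$ are both completions of the Liouville domain $(\{\rho\leq b\},\lambda_\psi)$. They are therefore symplectomorphic by a map which is the identity on that domain. Consider the chain
$$(W,\omega_{\varphi_0})\dashrightarrow(W,\omega_\psi)\cong(U,\omega_{\psi'})\dashrightarrow(U,\omega_{\tilde\varphi})\xrightarrow{\ F\ }(U,\omega_{\varphi_j}).$$
The dashed arrows are symplectic embeddings of arbitrarily large compact sets, given by Lemma \ref{moser.lem}. For the first we use \eqref{periods.eq}. For the second we use that $\psi'=\tilde\varphi$ near the $L^i$.

The composition embeds each $B^i$ symplectically and takes $L^i$ to $L_i$. So each $L_i$ is a copy of $\Lambda$ in $(U,\omega_{\varphi_j})$. By \cite{EG} and \eqref{standard.eq},
$$(U,\omega_{\varphi_j})\cong(U,\omega_{\psi'})\cong(W,\omega_\psi)\cong(\R^{2n},\omega_0).$$
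Hence the $L_i$ are related by compactly supported Hamiltonian isotopies. Take $B$ to be a closed ball whose interior contains the $L_i$ and the supports of these isotopies.
\end{proof}

\subsection{The compact case}

\begin{proof}[Proof of Theorem \ref{main.thm}]
Let $U$, $B$ and $L_i$ be as above, and let $\omega$ be the KE form of $U$. The manifold $U$ is Stein, tame and contractible. Corollary \ref{limit.cor} therefore gives compact KE manifolds $M_j$ and embeddings $e_j$, such that the pulled-back metrics converge smoothly to $\omega$ on compact sets.

Apply Lemma \ref{persist.lem} to $\bigsqcup L_i$, with a cut-off function equal to $1$ near all of $B$. For large $j$, the map $e_j\circ F_j$ embeds $(B,\omega)$ symplectically in $M_j$. It takes the $L_i$ to disjoint embedded minimal Lagrangians, whose volumes tend to $\Vol(L_i)$. This gives (b). The Hamiltonian isotopies are supported in the interior of $B$, so they carry over to $M_j$. This gives (a).
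\end{proof}

\paragraph{Concluding remarks.} We end by comparing the examples with the evidence listed in the introduction.

First, take $L_i\cong T^{n-4}\times S^4$, which is orientable. The $L_i$ are critical points of the $J$-volume in one component of the space of totally real submanifolds. By the strict convexity proved in \cite{LP2}, no two of them are joined by a geodesic of that space. So convexity gives no global conclusion, because the boundary value problem for geodesics is not solvable even between Hamiltonian isotopic minimal Lagrangians.

Second, the role of the dimension can be read from holomorphic discs. The Maslov form of a minimal Lagrangian vanishes, so a disc of Maslov index $m$ with boundary on it has area $-\pi m$. Non-constant pseudo-holomorphic discs thus have $m\leq-1$, and non-constant spheres have negative Chern number. For $n\leq3$ all such curves have negative expected dimension, so by \cite{Laz} none exist for a generic compatible almost complex structure. Chekanov's theorem \cite{Chek} then shows that the Lagrangian is non-displaceable.

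By contrast, our factor $L_D$ bounds a holomorphic disc in the line $\{y=z=0\}$. Its Maslov index is $2-k=3-\dim L_D$, so its expected dimension is zero. Negative Ricci curvature does not exclude such discs once the dimension is at least $4$.

\begin{thebibliography}{99}
\bibitem{Aub} T.~Aubin, \emph{\'Equations du type Monge--Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. 102 (1978), 63--95.
\bibitem{CM} R.~Casals and E.~Murphy, \emph{Legendrian fronts for affine varieties}, Duke Math. J. 168 (2019), 225--323; arXiv:1610.06977.
\bibitem{Chek} Yu.~Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. 95 (1998), 213--226.
\bibitem{CY} S.-Y.~Cheng and S.-T.~Yau, \emph{On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980), 507--544.
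\bibitem{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.
\bibitem{CE2} K.~Cieliebak and Y.~Eliashberg, \emph{The topology of rationally and polynomially convex domains}, Invent. Math. 199 (2015), 215--238; arXiv:1305.1614.
\bibitem{EEMS} T.~Ekholm, Y.~Eliashberg, E.~Murphy and I.~Smith, \emph{Constructing exact Lagrangian immersions with few double points}, Geom. Funct. Anal. 23 (2013), 1772--1803.
\bibitem{EG} Y.~Eliashberg and M.~Gromov, \emph{Convex symplectic manifolds}, Proc. Sympos. Pure Math. 52, Part 2 (1991), 135--162.
\bibitem{FMJ} G.~Freudenburg and L.~Moser-Jauslin, \emph{Embeddings of Danielewski surfaces}, Math. Z. 245 (2003), 823--834.
\bibitem{Gold} E.~Goldstein, \emph{Volume minimization for Lagrangian submanifolds in complex manifolds with negative first Chern class}, arXiv:math/0301191.
\bibitem{Hor} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.
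\bibitem{Joy} D.~Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. 2 (2015), 1--62.
\bibitem{Laz} L.~Lazzarini, \emph{Existence of a somewhere injective pseudo-holomorphic disc}, Geom. Funct. Anal. 10 (2000), 829--862.
\bibitem{LT} P.-H.~Lee and C.-J.~Tsai, \emph{Dynamical stability of minimal Lagrangians in K\"ahler--Einstein manifolds of non-positive curvature}, arXiv:2406.04602.
\bibitem{Lee} Y.-I.~Lee, \emph{Lagrangian minimal surfaces in K\"ahler--Einstein surfaces of negative scalar curvature}, Comm. Anal. Geom. 2 (1994), 579--592.
\bibitem{LW} Y.-I.~Lee and M.-T.~Wang, \emph{Hamiltonian stationary cones and self-similar solutions in higher dimension}, Trans. Amer. Math. Soc. 362 (2010), 1491--1503.
\bibitem{LP1} J.~D.~Lotay and T.~Pacini, \emph{From Lagrangian to totally real geometry: coupled flows and calibrations}, Comm. Anal. Geom. 28 (2020), 607--675.
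\bibitem{LP2} J.~D.~Lotay and T.~Pacini, \emph{Complexified diffeomorphism groups, totally real submanifolds and K\"ahler--Einstein geometry}, Trans. Amer. Math. Soc. 371 (2019), 2665--2701.
\bibitem{LP3} J.~D.~Lotay and T.~Pacini, \emph{From minimal Lagrangian to $J$-minimal submanifolds: persistence and uniqueness}, arXiv:1704.08226.
\bibitem{LMN} B.~Lowe, F.~C.~Marques and A.~Neves, \emph{Counting minimal Lagrangians via Mirzakhani functions}, arXiv:2605.04614.
\bibitem{Mir} A.~E.~Mironov, \emph{New examples of Hamilton-minimal and minimal Lagrangian manifolds in $\C^n$ and $\C\P^n$}, Sb. Math. 195 (2004), 85--96.
\bibitem{MS} E.~Murphy and K.~Siegel, \emph{Subflexible symplectic manifolds}, Geom. Topol. 22 (2018), 2367--2401; arXiv:1510.01867.
\bibitem{Oh} Y.-G.~Oh, \emph{Second variation and stabilities of minimal Lagrangian submanifolds in K\"ahler manifolds}, Invent. Math. 101 (1990), 501--519.
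\bibitem{Sav} O.~Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.
\bibitem{TY} R.~P.~Thomas and S.-T.~Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. 10 (2002), 1075--1113.
\bibitem{Yau} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978), 339--411.
\end{thebibliography}

\end{document}
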